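\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\U{{\bf U}}
\def\Sg{\Sigma}
\def\ga{\gamma}
\def\ep{\varepsilon}
\def\Hc{{\cal H}_{con}}
\def\Pc{{\cal P}}
\def\re{{\rm Re}\,}
\def\hb{\vrule height0.18cm width0.14cm $\,$}

\title{Lower and upper bounds for the actions of closed characteristics on compact convex hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Every smooth compact strictly convex hypersurface in $\R^{2n}$ is now known to carry at least $n$ closed characteristics. We study how long these orbits may have to be. For every $n\ge4$ and every $L>0$, we construct a real analytic convex hypersurface in the unit ball with only three closed characteristics of action at most $L$. Thus the action bound in the Ekeland--Lasry theorem fails without pinching, even up to a constant factor. For $n\ge5$ the symplectic analogue of Minkowski's second theorem fails as well. In terms of the pinching ratio $\rho$, the $n$-th closed characteristic can have action of order at least $\rho^{n-2}$. Conversely, we find $[n/2]$ closed characteristics, and $n$ in the centrally symmetric case, whose actions are bounded by a polynomial in $\rho$. No non-degeneracy is assumed.}
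\end{abstract}

\section{Introduction and main results}

We write $\Hc(2n)$ for the set of smooth compact hypersurfaces $\Sg\subset\R^{2n}$ with positive principal curvatures which enclose the origin. Each such $\Sg$ is the level set $H^{-1}(1)$ of a unique function $H$ that is positively homogeneous of degree two. A {\it closed characteristic} on $\Sg$ is a solution $(\tau,y)$, with $\tau>0$, of
\begin{equation}\label{1.1}
\dot y=JH'(y),\qquad H(y)=1,\qquad y(\tau)=y(0),
\end{equation}
where $J$ is multiplication by $\sqrt{-1}$ on $\R^{2n}=\C^n$. With this normalization the action $\frac12\int_0^\tau Jy\cdot\dot y\,dt$ equals $\tau$. A solution is {\it prime} when $\tau$ is its least period, and solutions with different images are {\it geometrically distinct}. Let ${\cal N}(\Sg,L)$ count the geometrically distinct prime closed characteristics of action at most $L$, and put
\[
A_k(\Sg)=\inf\{L\mid {\cal N}(\Sg,L)\ge k\}.
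\]
We call $\Sg$ {\it symmetric} if $\Sg=-\Sg$.

One closed characteristic always exists, by the theorems of P. Rabinowitz \cite{Rab} and A. Weinstein \cite{Wei2} of 1978. The conjecture that there are at least $n$ of them is recorded in I. Ekeland's book \cite{Eke}. In \cite{LoZ} of 2002, Y. Long and C. Zhu found $[n/2]+1$ of them, and in \cite{LLZ} of the same year C. Liu, Y. Long and C. Zhu found $n$ on every symmetric $\Sg$. The cases $n=3,4$ were settled in \cite{WHL} and \cite{Wan}. H. Duan and H. Liu \cite{DuL} carried the theory of I. Ekeland and H. Hofer \cite{EkH} over to star-shaped hypersurfaces, and with it extended the results of \cite{LoZ}, \cite{WHL}, \cite{Wan} to the dynamically convex case. In \cite{CGG1} of 2024, E. \c Cineli, V. Ginzburg and B. G\"urel proved the conjecture for all $n$ and all dynamically convex hypersurfaces; see also \cite{CGG2}.

These multiplicity proofs use high iterates which depend on $\Sg$, and give no bound for the actions. The situation under a pinching condition is different. If $\Sg$ lies between concentric spheres of radii $r$ and $R$ with $R^2<2r^2$, the theorem of I. Ekeland and J.-M. Lasry \cite{EkL} of 1980 gives
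\begin{equation}\label{1.2}
A_n(\Sg)\le\pi R^2 .
\end{equation}
Star-shaped and contact versions can be found in \cite{BLMR}, in Theorem 3.12 of \cite{DuL} and in \cite{Ker}. Every ellipsoid in the ball of radius $R$ satisfies (\ref{1.2}) too. Since pinching is no longer needed for the existence of $n$ orbits, one may expect that it is not needed for (\ref{1.2}) either, at least up to a constant depending on $n$. Our first result shows that this is false, and that the failure begins no later than the fourth orbit.

\medskip

{\bf Theorem 1.1.} {\it For every $n\ge4$ and $L>0$, there is a real analytic symmetric $\Sg\in\Hc(2n)$ contained in the unit ball such that ${\cal N}(\Sg,L)=3$.}

\medskip

Let $V(\Sg)$ be the volume enclosed by $\Sg$. The inequality $A_1^n\le C^nn!\,V$ of \cite{AMO} resembles Minkowski's first theorem on lattices. Ellipsoids also satisfy the analogue of his second theorem, namely $A_1\cdots A_n\le n!\,V$. General convex hypersurfaces do not.

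\medskip

{\bf Corollary 1.2.} {\it On $\Hc(2n)$, the ratio $A_4^n/V$ is unbounded if $n\ge4$, and the ratio $A_1\cdots A_n/V$ is unbounded if $n\ge5$.}

\medskip

Any bound for $A_k$ with $k\ge4$ must therefore involve the shape of $\Sg$. For $\rho\ge1$, let $\Pc_\rho(2n)$ consist of those $\Sg\in\Hc(2n)$ for which
\begin{equation}\label{1.3}
\frac{2\pi}{\rho}I\le H''(z)\le2\pi I,\qquad\forall\,z\ne0 .
\end{equation}
Such a $\Sg$ lies between the spheres with $\pi r^2=1$ and $\pi R^2=\rho$.

\medskip

{\bf Theorem 1.3.} {\it Let $4\le k\le n$ and $\rho>n\cdot n!+1$. Then some symmetric $\Sg\in\Pc_\rho(2n)$ satisfies}
\[
A_k(\Sg)\ge(\rho-n\cdot n!)^{k-2}.
\]

The argument of Ekeland and Lasry still yields about $n/\rho$ orbits of action at most $\pi R^2$ when $\rho\ge 2$, as A. Ambrosetti and G. Mancini observed in \cite{AmM}. This count is optimal up to a factor two and an additive constant.

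\medskip

{\bf Theorem 1.4.} {\it Let $n\ge4$, and let $N<\rho<N+1$ for an integer $N\ge3$. Then}
\[
\frac nN\le\min_{\Sg\in\Pc_\rho(2n)}{\cal N}(\Sg,\rho)\le\frac{2n}N+3 .
\]
{\it For $N=3$ the minimum is at most $[(n+3)/2]$, which is less than $n$.}

\medskip

In particular, the constant $2$ in the hypothesis of (\ref{1.2}) cannot be replaced by any number greater than $3$. Finally we show that a polynomial in $\rho$, as in Theorem 1.3, is the correct kind of bound.

\medskip

{\bf Theorem 1.5.} {\it Let $n\ge2$ and $\kappa=(2n^2+2)^{n^2}$. Every $\Sg\in\Pc_\rho(2n)$ satisfies $A_{[n/2]}(\Sg)\le(100n\rho)^\kappa$. If $\Sg$ is also symmetric, then $A_n(\Sg)\le(100n\rho)^\kappa$.}

\medskip

{\bf Remark 1.6.} (i) Our examples are small perturbations of an ellipsoid whose axes have the integer periods $1,1,q_1,\dots,q_{n-2}$. The orbit of period $q_j$ belongs to a family which also contains the $q_j$-th iterates of the short orbits. We choose the perturbation so that it merges with an iterate of a degenerate short orbit. One short orbit can serve for all $j$, up to the first common multiple of two of the $q_j$. The reduction to critical points of an invariant function goes back to A. Weinstein \cite{Wei1} and J. Moser \cite{Mos}. Merging critical points into degenerate ones is a classical idea, cf. F. Takens \cite{Tak}. The proof of Theorem 1.5 makes the common index jump arguments of \cite{LoZ} and \cite{LLZ} uniform.

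(ii) We do not settle the multiplicity conjecture for general star-shaped hypersurfaces. We also do not know whether $A_3\le C(n)R^2$ on $\Hc(2n)$, or whether $A_n$ is bounded on all of $\Pc_\rho(2n)$. No attempt is made to optimize $\kappa$.

\medskip

The rest of the paper has five sections. Section 2 reduces the count of closed characteristics near a resonant ellipsoid to a finite dimensional problem, and Section 3 solves that problem. Section 4 contains a uniform index jump lemma. The results above are proved in Section 5. Section 6, an appendix, states the facts from index iteration theory and Ekeland--Hofer theory that we use. Our examples do not depend on these facts.

Throughout, $\N$ is the set of positive integers and $\U$ is the unit circle in $\C$. For $x\in\R$, we write $[x]$ for its integer part, $\lceil x\rceil=-[-x]$, and $\|x\|$ for its distance to $\Z$.

\section{Closed characteristics near a resonant ellipsoid}

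In Sections 2 and 3, integers $q_1,\dots,q_{n-2}\ge2$ are fixed. Write $z=(u,w)\in\C^2\times\C^{n-2}$ and let
\[
H_0(z)=\pi|u|^2+\pi\sum_j\frac{|w_j|^2}{q_j}=|\Lambda z|^2,
\]
where $\Lambda$ is a positive diagonal matrix. The Hamiltonian flow of $H_0$ is
\begin{equation}\label{2.1}
\varphi^t(u,w)=\big(e^{2\pi it}u,\ e^{2\pi it/q_1}w_1,\dots,e^{2\pi it/q_{n-2}}w_{n-2}\big).
\end{equation}
It commutes with $\Lambda$ and preserves the unit sphere $S\subset\C^n$. The word {\it invariant} will refer to this flow. For $k\in\N$, the fixed space of $\varphi^k$ is
\[
V_k=\{(u,w)\mid w_j=0\ \mbox{ whenever }q_j\nmid k\}.
\]
Given a smooth invariant function $f$ on $S$, define
\[
F(z)=H_0(z)\,f(\Lambda z/|\Lambda z|),\qquad H_\delta=H_0+\delta F,\qquad\Sg_\delta=H_\delta^{-1}(1).
\]
Then $\Sg_\delta\in\Hc(2n)$ for small $\delta$. By homogeneity, $F'$ is globally Lipschitz.

\medskip

{\bf Proposition 2.1.} {\it Let $L>1$ be a non-integer. Suppose that the critical points of $f$ in $\bigcup_{k<L}V_k$ form exactly $p$ orbits of $\varphi$, all lying in $V_1$. Then ${\cal N}(\Sg_\delta,L)=p$ for all small $\delta>0$, and the actions of these $p$ closed characteristics tend to $1$ as $\delta\to0$.}

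\medskip

{\bf Proof.} The point $\Lambda z/|\Lambda z|$ is critical for $f$ if and only if $F'(z)$ is parallel to $H_0'(z)$. In that case $F'(z)=cH_0'(z)$, where $c$ is the critical value. So each of the $p$ critical orbits gives a prime closed characteristic $t\mapsto\varphi^{(1+\delta c)t}z$ of action $(1+\delta c)^{-1}$.

To exclude other orbits, we use the following fact: a non-constant $T$-periodic orbit of a $\lambda$-Lipschitz vector field has $\lambda T\ge2$. Indeed, if $v$ is its greatest speed, then its diameter is at most $Tv/2$. The velocity has mean zero, so $v\le\lambda Tv/2$.

Consider a sequence $\delta\to0^+$ and points $z=z_\delta\in\Sg_\delta$ of period $\tau=\tau_\delta\le L$. By the fact above, these periods stay away from zero. Along a subsequence they converge to a period of $\varphi$ on $\Sg_0$, that is, to a positive integer $k<L$. Put $P=\varphi^k$. The flows of $H_0$ and $F$ commute, and therefore $z=P\psi(z)$, where $\psi$ is the time-one map of
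\[
K=(\tau-k)H_0+\delta\tau F .
\]
The Lipschitz constants of $K'$ and of $e=\psi-{\rm id}$ tend to zero. The map $e$ commutes with $P$, and $e(z)=P^{-1}z-z$. Hence
\[
|(P-I)^2z|=|e(Pz)-e(z)|\le o(1)\,|(P-I)z| .
\]
Since $P$ is a fixed diagonal matrix, this forces $Pz=z$ for small $\delta$. Then $\psi(z)=z$, and the fact above gives $K'(z)=0$. Thus $z\in V_k$ and $F'(z)$ is parallel to $H_0'(z)$. So $z$ lies on one of the $p$ orbits already found. \hfill\hb

\section{Invariant functions with few critical orbits}

For $s\in\N$, let $S_s$ be the set of points of $S$ at which at most $s$ of the coordinates $w_j$ are non-zero. We construct an invariant function on $S$ with only $s+2$ critical orbits in $S_s$.

\subsection{The case $s=1$}

{\bf Proposition 3.1.} {\it Let $0<\ep<1/(q_j^2+q_j)$ for all $j$, and let $f$ be the restriction to $S$ of the invariant polynomial}
\[
|u_2|^2\,\re(\bar u_1u_2)+\ep\sum_j\re(\bar u_2w_j^{q_j}).
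\]
{\it Its critical points in $S_1$ form three orbits, given by $w=0$ and $u_2/u_1\in\{0,\pm\sqrt3\}$.}

\medskip

{\bf Proof.} Take a critical point at which $w_i=0$ for $i\ne j$. Write $q=q_j$, $G=|u_2|^2\re(\bar u_1u_2)$ and $W=\ep\,\re(\bar u_2w_j^q)$. The gradient of the polynomial at this point equals $\lambda z$ for some $\lambda\in\R$. Its $u_1$- and $w_j$-components give
\begin{equation}\label{3.1}
|u_2|^2u_2=\lambda u_1,\qquad \ep q\,u_2\bar w_j^{\,q-1}=\lambda w_j .
\end{equation}
Euler's identity in the separate variables gives
\begin{equation}\label{3.2}
G=\lambda|u_1|^2,\qquad qW=\lambda|w_j|^2,\qquad 3G+W=\lambda|u_2|^2 .
\end{equation}

If $\lambda=0$, then $u_2=0$ by (\ref{3.1}). The $u_2$-component of the gradient is then $\ep w_j^q$, so $w=0$.

If $\lambda\ne0$, then (\ref{3.2}) yields $|u_2|^2=3|u_1|^2+|w_j|^2/q$, and so $|u_2|^2\ge1/(q+1)$. If $w_j\ne0$, we would get $|u_2|^3\le|\lambda|\le\ep q|u_2|$ from (\ref{3.1}), contrary to the choice of $\ep$. Hence $w=0$ and $|u_2|^2=3|u_1|^2$. Moreover $u_2/u_1$ is real by (\ref{3.1}).

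Conversely, the three orbits are critical for $f|_{\{w=0\}}$. They are critical for $f$ because all $q_j\ge2$. \hfill\hb

\subsection{The general case}

For $1\le l\le s$, put $c_l=1/l$, $a_l(u)=lu_1+u_2$, $b_l(u)=lu_1-u_2$, and
\[
G_l(u)=|b_l|^2\,\re(\bar a_lb_l)=|lu_1-u_2|^2\,(l^2|u_1|^2-|u_2|^2).
\]
We regard $\hat G_l=G_l/|u|^4$ as a function on $\C P^1$, with coordinate $\zeta=u_2/u_1$. It has the sign of $l-|\zeta|$.

\medskip

{\bf Lemma 3.2.} {\it There is a smooth function $g$ on $\C P^1$ whose critical points are exactly $0,1,\dots,s,\infty$, and such that $g-c_l=\mu_l\hat G_l$ for each $l$. Here $\mu_l$ is a smooth positive function which is constant near the circle $|\zeta|=l$.}

\medskip

{\bf Proof.} Write $\zeta=(l+x)e^{i\theta}$. Then $\hat G_l=-k(x)\,x\,d$, where $k$ is smooth and positive, and
\[
d=|l-\zeta|^2=x^2+4l(l+x)\sin^2(\theta/2).
\]
For small $|x|$ we have $\partial_x(xd)\ge d/2$, and hence $\partial_x\hat G_l\le-kd/4$. So in a thin annulus around $|\zeta|=l$, the radial derivative of $\hat G_l$ is negative except at $\zeta=l$. That point is critical for $\hat G_l$.

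Choose a smooth function $g_0=g_0(|\zeta|)$ on $\C P^1$ with $g_0'<0$ on $(0,\infty)$ and $g_0(l)=c_l$. Choose cut-off functions $\lambda_l(|\zeta|)\in[0,1]$, supported in these disjoint annuli, equal to $1$ near $l$, and monotone on each side of $l$. Take a constant $\mu>0$ so small that $\mu|\hat G_l|\le|g_0-c_l|$ on the support of $\lambda_l$. Put
\[
g=g_0+\sum_l\lambda_l\,(c_l+\mu\hat G_l-g_0).
\]
Then $\lambda_l'\,(c_l+\mu\hat G_l-g_0)\le0$. Hence the radial derivative of $g$ is negative away from the listed points, all of which are critical. In particular $g-c_l$ has the sign of $l-|\zeta|$. It equals $\mu\hat G_l$ near $|\zeta|=l$, and the lemma follows. \hfill\hb

\medskip

We need two more cut-off functions on $[0,1]$. Let $\alpha=0$ on $[0,\frac12]$, $\alpha(1)=1$, and
\[
\alpha(r)=\Big(1+\exp\Big(\frac1t-\frac1{1-t}\Big)\Big)^{-1},\qquad t=2r-1\in(0,1).
\]
Then $\alpha$ is smooth, $\alpha(\frac34)=\frac12$, the function $1-\alpha$ vanishes to infinite order at $1$, and
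\begin{equation}\label{3.3}
r\alpha'\ge8\alpha(1-\alpha).
\end{equation}
Let $\chi:[0,1]\to[0,1]$ be smooth, with $\chi=1$ on $[0,\frac34]$ and $\chi=0$ on $[\frac78,1]$. Below, $\alpha$ and $\chi$ are evaluated at $r=|u|$, and $g$ is evaluated at $u_2/u_1$.

\medskip

{\bf Lemma 3.3.} {\it If $\ep_1>0$ is small, and $\ep_2>0$ is small depending on $\ep_1$, then for all $l$ and all $\sigma\in\U$ the function}
\[
\Phi(u)=\alpha\,(g-c_l)+\ep_1\chi\,G_l(u)+\ep_2(1-\alpha)\,\re\big(\sigma\,\overline{b_l(u)}\big)
\]
{\it has no critical point in the open unit ball of $\C^2$.}

\medskip

{\bf Proof.} We drop the index $l$. Multiplying $u$ by a unit complex number, we may assume that $\sigma=1$.

For $r\le\frac12$ we have $\Phi=\ep_1|b|^2\re(\bar ab)+\ep_2\re b$, and $(a,b)$ are linear coordinates. The derivative in $a$ vanishes only where $b=0$. There $d\Phi=\ep_2\,d\,\re b\ne0$.

For $\frac12\le r<1$, write $u=rv$ with $|v|=1$. Then
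\[
\Phi=\Theta(r,v)\,G(v)+\ep_2\Psi(r)\,\re b(v),\qquad
\Theta=\alpha\mu_l+\ep_1\chi r^4,\quad\Psi=r(1-\alpha).
\]
On $[\frac12,\frac34]$, (\ref{3.3}) gives $r\Theta_r\ge4\Theta$, while $r\Psi'\le\Psi$. On $[\frac34,1)$ it gives $-\alpha'\le\Psi'<0$, while $\Theta_r\ge\alpha'\mu_l/2$ if $\ep_1$ is small. Fix such an $\ep_1$. On the whole interval $[\frac12,1)$ we then have
\begin{equation}\label{3.4}
\Theta\ge\frac{\ep_1}{16},\qquad\Theta_r>0,\qquad|\Psi'|\le C\,\Theta_r,\qquad\frac{\Theta_r}\Theta\ge4\,\frac{\Psi'}\Psi,
\end{equation}
with $C$ independent of $\ep_2$.

Suppose that $rv$ is a critical point. Differentiation in $r$ gives
\begin{equation}\label{3.5}
\Theta_r\,G(v)+\ep_2\Psi'\,\re b(v)=0 .
\end{equation}
So $G(v)=O(\ep_2)$ by (\ref{3.4}). For small $\ep_2$, the point $v$ therefore lies in the region where $\mu_l$ is constant. There, differentiation along $S^3$ gives
\begin{equation}\label{3.6}
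\Theta\,dG+\ep_2\Psi\,d\,\re b=0 .
\end{equation}
Hence $dG(v)=O(\ep_2)$ too. On $S^3$, the equations $G=0$, $dG=0$ hold only on the circle $b=0$. Thus $v$ approaches this circle as $\ep_2\to0$, uniformly in $r$.

Near the circle we use the coordinates $p=b/a$ and $e^{i\vartheta}=a/|a|$ on $S^3$. Then $|a|$ is a smooth positive function of $p$, and
\[
G=|a|^4|p|^2\,\re p,\qquad\re b=|a|\,\re(pe^{i\vartheta}).
\]
Evaluating (\ref{3.6}) on the radial vector field of the $p$-plane, we obtain
\begin{equation}\label{3.7}
(3+O(|p|))\,\Theta\,G+(1+O(|p|))\,\ep_2\Psi\,\re b=0 .
\end{equation}
If $G(v)\ne0$, then (\ref{3.5}) and (\ref{3.7}) give $\Theta_r/\Theta=(3+O(|p|))\Psi'/\Psi$. For small $|p|$ this contradicts the second and fourth inequalities of (\ref{3.4}).

If $G(v)=0$, then $\re b=0$ by (\ref{3.7}). The $\vartheta$-component of (\ref{3.6}) gives ${\rm Im}\,b=0$. So $b=0$. But there $dG=0$ and $d\,\re b\ne0$, which contradicts (\ref{3.6}). \hfill\hb

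\medskip

{\bf Proposition 3.4.} {\it For each $s\in\N$, there is a smooth invariant function $f$ on $S$ whose critical points in $S_s$ form exactly $s+2$ orbits, all lying in $\{w=0\}$.}

\medskip

{\bf Proof.} {\bf Step 1.} {\it Definition of $f$.}

For $w\ne0$ put $\hat w=w/|w|$ and $h(\hat w)=\sum_j|\hat w_j|^4$. The gradient $X$ of $h$ on the unit sphere of $\C^{n-2}$ has the components
\[
X_j=4(|\hat w_j|^2-h)\,\hat w_j .
\]
Its flow preserves the arguments of the non-zero coordinates. Its zeros form the tori
\[
T_I=\{\hat w\mid|\hat w_j|^2=1/|I|\ \mbox{ for }j\in I\},\qquad\emptyset\ne I\subset\{1,\dots,n-2\},
\]
and $h=1/|I|$ on $T_I$.

For each $I$ with $|I|\le s$, let $j=\min I$ and $\sigma_I=(w_j/|w_j|)^{q_j}$. Choose a smooth function $\kappa_I$ of the numbers $|\hat w_i|^2$, equal to $1$ near $T_I$ and supported in $\{\hat w_j\ne0\}$. We take the supports of the $\kappa_I$ to be disjoint. Define
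\begin{equation}\label{3.8}
f=\alpha g+(1-\alpha)h+\sum_{|I|\le s}\kappa_I\Big(\ep_1\chi\,G_{|I|}(u)+\ep_2(1-\alpha)\,\re\big(\sigma_I\overline{b_{|I|}(u)}\big)\Big).
\end{equation}
The flow (\ref{2.1}) multiplies both $\sigma_I$ and $b_l(u)$ by $e^{2\pi it}$, so $f$ is invariant. It is smooth near $u=0$ because $\alpha$ vanishes there. Near $w=0$ we have $\chi=0$. There $f-g$ is the product of $1-\alpha$, which vanishes to infinite order in $w$, and a function whose derivatives grow at most like powers of $1/|w|$. So $f$ is smooth, and $f-g$ vanishes to infinite order along $w=0$. By Lemma 3.2, $f$ has exactly $s+2$ critical orbits in $\{w=0\}$.

\medskip

{\bf Step 2.} {\it There is no critical point in $S_s$ with $w\ne0$.}

Consider the compact set of those $\hat w$ with at most $s$ non-zero coordinates. Every $\kappa_I$ is constant near each zero of $X$ in this set. Hence $|X\kappa_I|\le C|X|^2$ on it. Also $X\sigma_I=0$ and $\chi\le C(1-\alpha)$. We let $X$ act with $u$ and $|w|$ fixed. For small $\ep_1,\ep_2$ we obtain
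\[
Xf\ge\frac12(1-\alpha)|X|^2\qquad\mbox{on }S_s\cap\{w\ne0\}.
\]
So at a critical point in this set, $\hat w\in T_I$ for some $I$ with $l=|I|\le s$. Fix this $\hat w$. By (\ref{3.8}),
\[
f\big(u,\sqrt{1-|u|^2}\,\hat w\big)=c_l+\Phi(u),\qquad|u|<1,
\]
where $\Phi$ is the function of Lemma 3.3 with $\sigma=\sigma_I(\hat w)$. It has no critical point if $\ep_1,\ep_2$ are chosen as in that lemma. \hfill\hb

\medskip

{\bf Theorem 3.5.} {\it Let $s\in\N$ and let $L>1$ be a non-integer. Assume that no positive integer $k<L$ is divisible by $q_j$ for more than $s$ indices $j$. Then there are $\Sg_\delta\in\Hc(2n)$, converging in $C^\infty$ to $H_0^{-1}(1)$ as $\delta\to0^+$, with}
\[
{\cal N}(\Sg_\delta,L)=s+2 .
\]
{\it The actions of these $s+2$ orbits tend to $1$. The $\Sg_\delta$ are symmetric if all $q_j$ are odd, and real analytic if $s=1$.}

\medskip

{\bf Proof.} The assumption says that $V_k\cap S\subset S_s$ for $k<L$. Apply Proposition 2.1 to the function of Proposition 3.1 if $s=1$, and to that of Proposition 3.4 otherwise. If all $q_j$ are odd, then $\varphi^t=-I$ for $t=q_1\cdots q_{n-2}/2$. So $H_\delta$ is even. \hfill\hb

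\section{A uniform index jump lemma}

In this section $n\ge2$, and we use the notation of the appendix. We call $\ga:[0,T]\to{\rm Sp}(2n)$ {\it admissible} if $T\ge\frac12$ and $\ga$ is the fundamental solution of $\dot\xi=JM(t)\xi$, where $M$ is continuous, symmetric and $T$-periodic with $M\ge(\pi/\rho)I$. For such a path put $B(\phi)=i_\omega(\ga)$, where $\omega=e^{2\pi i\phi}$. By Proposition 6.2,
\begin{equation}\label{4.1}
B(\phi)\ge n\quad\mbox{for }|\phi|<\frac1{4\rho},\qquad\hat i(\ga)=\int_0^1B\,d\phi\ge\frac1\rho .
\end{equation}
The {\it angles} of $\ga$ are the numbers $\theta\in(0,\frac12)$ for which $e^{2\pi i\theta}$ is an eigenvalue of $\ga(T)$. There are at most $n$ of them. We put $d(\theta)=\min\{\theta,\frac12-\theta\}$.

The usual index jump theorem needs a long iteration time when some $d(\theta)$ is small. The next lemma allows us to leave the very small ones out of the recurrence condition.

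\medskip

{\bf Lemma 4.1.} {\it Let $\ga$ be admissible and $0<\eta\le(100n\rho)^{-1}$. Let $K\ge4$ and $D$ be even integers with $|K\hat i(\ga)-D|<1$. Assume that every angle $\theta$ satisfies one of the conditions}
\[
\mbox{(a)}\ \ d(\theta)\ge\eta\ \mbox{ and }\ \|K\theta\|<\eta,\qquad\qquad\mbox{(b)}\ \ (K+1)\,d(\theta)<\eta .
\]
{\it Then}
\begin{align}
i_1(\ga^k)&\ge D+n,&&\forall\,k\ge K+1,\label{4.2}\\
i_1(\ga^k)+\nu_1(\ga^k)&\le D,&&\forall\,k\le K-1,\label{4.3}\\
i_1(\ga^k)+\nu_1(\ga^k)&\le D-n,&&\forall\,k\le K-2.\label{4.4}
\end{align}

{\bf Proof.} By the monotonicity in Proposition 6.2, it suffices to treat $k=K+1$, $K-1$ and $K-2$. Let $p_\theta$ be the integer nearest to $K\theta$. In both cases (a) and (b) we have $|K\theta-p_\theta|<\eta$. For the three values of $k$, the number $k\theta$ is not an integer, and $[k\theta]$ is as follows:
\[
\begin{array}{l|ccc}
 &k=K+1&k=K-1&k=K-2\\ \hline
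\theta<\eta&p_\theta&p_\theta&p_\theta\\
\eta\le\theta\le\frac12-\eta&p_\theta&p_\theta-1&p_\theta-1\\
\theta>\frac12-\eta&p_\theta&p_\theta-1&p_\theta-2
\end{array}
\]
Put $s_\theta=B(\theta^-)-B(\theta^+)$ and $b=B(\frac12^-)$. For $0<|\phi|<\frac12$ with $|\phi|$ not an angle, we have $B(\phi)=b+\sum_{\theta>|\phi|}s_\theta$. Hence $\hat i(\ga)=b+2\sum s_\theta\theta$. Since $\sum|s_\theta|\le n$, the even integer $Kb+2\sum s_\theta p_\theta$ is within $2n\eta$ of $K\hat i(\ga)$. It therefore equals $D$.

For our three values of $k$, the Bott-type formula reads
\[
i_1(\ga^k)=(k-1)b+2\sum_\theta s_\theta[k\theta]+B(0)+\frac{1+(-1)^k}2\Big(B(\tfrac12)-b\Big).
\]
Let $\beta_0=B(\eta^-)$ and $\beta_1=B((\frac12-\eta)^+)$. Write $e_0=B(0)+\nu_1(\ga)$ and $e_1=B(\frac12)+\nu_{-1}(\ga)$. Inserting the table, we get
\begin{align*}
i_1(\ga^{K+1})&=D+B(0),\\
i_1(\ga^{K-1})+\nu_1(\ga^{K-1})&=D+e_0-2\beta_0,\\
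i_1(\ga^{K-2})+\nu_1(\ga^{K-2})&=D+e_0+e_1-2\beta_0-2\beta_1 .
\end{align*}
By (\ref{4.1}), $B(0)\ge n$ and $\beta_0\ge n$. This proves (\ref{4.2}).

Let $2t_0$, $2t$ and $2t_1$ be the total algebraic multiplicities of the eigenvalues $e^{2\pi i\phi}$ of $\ga(T)$ with $|\phi|$ in $[0,\eta)$, $[\eta,\frac12-\eta]$ and $(\frac12-\eta,\frac12]$ respectively. Then $t_0+t+t_1\le n$. By Proposition 6.1(ii),
\[
e_0\le\beta_0+t_0,\qquad e_1\le\beta_1+t_1,\qquad\beta_1\ge\beta_0-t .
\]
Thus $e_0-2\beta_0\le t_0-\beta_0\le0$, and
\[
e_0+e_1-2\beta_0-2\beta_1\le t_0+t_1+t-2\beta_0\le-n .
\]
These are (\ref{4.3}) and (\ref{4.4}). \hfill\hb

\medskip

{\bf Proposition 4.2.} {\it Let $\ga_1,\dots,\ga_p$ be admissible paths with $0\le p<n$ and $\hat i(\ga_j)\le4n$. Then there are an integer $N\ge8n$ with $\rho N\le(100n\rho)^\kappa$ and even integers $K_j\ge4$ such that (\ref{4.2})--(\ref{4.4}) hold for each $\ga_j$, with $K=K_j$ and $D=2N$.}

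\medskip

{\bf Proof.} Put $\eta_0=(100n\rho)^{-1}$ and $\eta_{l+1}=\eta_l^{2n^2+2}$. The paths have fewer than $n^2$ angles in total. So for some $0\le l<n^2$, no number $d(\theta)$ lies in $[\eta_{l+1},\eta_l)$. Set $\eta=\eta_l$.

Consider the numbers $1/\hat i(\ga_j)$ and $\theta/\hat i(\ga_j)$, where $\theta$ is an angle of $\ga_j$. There are fewer than $n^2$ of them. By Dirichlet's theorem, some positive multiple $N$ of $8n$, with $N\le8n(5/\eta)^{n^2}$, satisfies $\|Nx\|\le\eta/4$ for each of these numbers $x$.

Let $K_j$ be twice the integer nearest to $N/\hat i(\ga_j)$. Then $K_j\ge4$ and $|K_j\hat i(\ga_j)-2N|\le2n\eta<1$. Also $\|K_j\theta\|\le3\eta/4$ for every angle of $\ga_j$. By (\ref{4.1}),
\[
K_j+1\le3\rho N\le24n\rho\,(5/\eta)^{n^2}\le\eta^{-2n^2-1}.
\]
So an angle with $d(\theta)\ge\eta$ satisfies (a), and an angle with $d(\theta)<\eta_{l+1}$ satisfies (b). Lemma 4.1 now applies. Finally $\rho N\le1/\eta_{n^2}=(100n\rho)^\kappa$. \hfill\hb

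\section{Proofs of the main results}

We first normalize the hypersurfaces of Theorem 3.5. Suppose that all $q_j<\rho$. Then for a suitable constant $C$ and all small $\delta$, the function $H_\delta/(1+C\delta)$ satisfies (\ref{1.3}). Passing to its level set multiplies every action by $1+C\delta$. So in this case we may take the hypersurfaces of Theorem 3.5 in $\Pc_\rho(2n)$.

\medskip

{\bf Proof of Theorem 1.3.} Put $q_j=1+([\rho/n!]-j)\,n!$ for $1\le j\le n-2$. These integers are odd and satisfy $\rho-n\cdot n!<q_j<\rho$. A prime dividing two of them would divide $n!$, which is impossible. So they are pairwise coprime, and a positive integer divisible by $k-2$ of them is greater than $(\rho-n\cdot n!)^{k-2}$. Apply Theorem 3.5 with $s=k-3$ and with $L$ slightly greater than $(\rho-n\cdot n!)^{k-2}$. We obtain a symmetric $\Sg\in\Pc_\rho(2n)$ with ${\cal N}(\Sg,L)=k-1$. \hfill\hb

\medskip

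{\bf Proof of Theorem 1.1.} Take $\Sg$ from the preceding proof with $k=4$. It is real analytic and symmetric, and we may assume that $A_3(\Sg)\le2$. The dilation by $\sqrt{\pi/\rho}$ maps it into the unit ball and multiplies actions by $\pi/\rho$. The image has three prime closed characteristics of action at most $2\pi/\rho$. All the others have action at least $\pi(\rho-n\cdot n!)^2/\rho$. It remains to take $\rho$ large. \hfill\hb

\medskip

{\bf Proof of Corollary 1.2.} The first assertion follows from Theorem 1.1. For the second, use the same $\Sg$ before the dilation. It is close to an ellipsoid of volume $q_1\cdots q_{n-2}/n!$, so $V(\Sg)\le\rho^{n-2}$. The three short actions are close to $1$. Hence
\[
\frac{A_1\cdots A_n}V\ge\frac{(\rho-n\cdot n!)^{2(n-3)}}{2\rho^{n-2}},
\]
and the right side tends to infinity with $\rho$ when $n\ge5$. \hfill\hb

\medskip

{\bf Proof of Theorem 1.4.} Let $\Sg\in\Pc_\rho(2n)$ have ${\cal N}(\Sg,\rho)<\infty$. By Proposition 6.3, we have $c_1(\Sg)<\dots<c_n(\Sg)\le\rho$, and each prime orbit has at most $N$ iterates of action at most $\rho$. This gives the lower bound.

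There are $\lceil N/2\rceil$ integers in $(N/2,N]$, and no positive integer $k<\rho$ is divisible by two different ones. Choose $q_1,\dots,q_{n-2}$ among them, using each at most
\[
s=\Big\lceil\frac{n-2}{\lceil N/2\rceil}\Big\rceil
\]
times. Theorem 3.5 with $L=\rho$ gives ${\cal N}(\Sg,\rho)=s+2\le2n/N+3$. For $N=3$ we have $s+2=[(n+3)/2]$. \hfill\hb

\medskip

{\bf Proof of Theorem 1.5.} Put $L=(100n\rho)^\kappa$. We may assume that ${\cal N}(\Sg,L)<n$, since otherwise there is nothing to prove.

\medskip

{\bf Step 1.} {\it The basic paths.}

Let $\tilde H=\frac43H^{3/4}$. On $\Sg$ we have $\tilde H''=H''-\frac14H'\otimes H'$. Since $H'(z)=H''(z)z$ and $H''(z)z\cdot z=2$ on $\Sg$, the Cauchy--Schwarz inequality gives
\[
\tilde H''\ge\frac12H''\ge\frac\pi\rho I .
\]
To each prime closed characteristic $(\tau,y)$ with $\tau\le L$ we assign a {\it basic path} $\ga$. Suppose first that $\Sg$ is symmetric and $y(\R)=-y(\R)$. Then $y(t+\tau/2)=-y(t)$, so $\tilde H''(y(t))$ has period $\tau/2$. In this case we put $\ga=\ga_y|_{[0,\tau/2]}$, so that $\ga_y^m=\ga^{2m}$. In all other cases we put $\ga=\ga_y$. Every basic path is admissible, because $\tau\ge1$.

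Apply Proposition 4.2 to the basic paths with $\hat i(\ga)\le4n$. We obtain $N$ and $D=2N$. By Proposition 6.3,
\begin{equation}\label{5.1}
c_{N-n+1}(\Sg)<\dots<c_N(\Sg)\le\rho N\le L .
\end{equation}
These $n$ values have the degrees $D-n,D-n+2,\dots,D+n-2$. Each is carried by an iterate of one of our prime orbits, and so by an iterate $\ga^k$ of a basic path. A given iterate has only one action, so it carries at most one of the values.

\medskip

{\bf Step 2.} {\it Counting the carriers.}

If $\ga^k$ carries one of the values (\ref{5.1}), then $|k\hat i(\ga)-D|\le2n$ by Proposition 6.1(iii). When $\hat i(\ga)>4n$, this leaves at most one $k$. When $\hat i(\ga)\le4n$, let $K$ be the even integer given by Proposition 4.2. Then (\ref{4.2}) and (\ref{4.4}) leave only $k=K-1$ and $k=K$. If the degree is at least $D$, then (\ref{4.3}) also excludes $k=K-1$.

Exactly $[n/2]$ of the degrees are at least $D$, and we have shown that each prime orbit accounts for at most one of them. Hence ${\cal N}(\Sg,L)\ge[n/2]$.

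Now let $\Sg$ be symmetric. For an orbit with $y(\R)=-y(\R)$, only even $k$ occur. So it accounts for at most one of the $n$ values. The other orbits come in geometrically distinct pairs $y,-y$, with the same action and the same basic path. Each pair accounts for at most two values. Hence ${\cal N}(\Sg,L)\ge n$, contrary to our assumption. This proves the symmetric case. \hfill\hb

\section{Appendix}

We collect here the published results used in Sections 4 and 5. Let $\ga:[0,T]\to{\rm Sp}(2n)$ be a path with $\ga(0)=I$, and let $\ga^k$ be its $k$-th iterate. For $\omega\in\U$, let $i_\omega(\ga)$ be the $\omega$-index of \cite{Lon}. Let $\nu_\omega(\ga)$ and $m_\omega$ be the geometric and algebraic multiplicities of $\omega$ as an eigenvalue of $\ga(T)$. The mean index $\hat i(\ga)$ is the average of $i_\omega(\ga)$ over $\U$.

\medskip

{\bf Proposition 6.1.} (cf. Sections 9.1, 9.2 and 10.1 of \cite{Lon})

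{\it (i) The Bott-type formulas $i_1(\ga^k)=\sum_{\omega^k=1}i_\omega(\ga)$ and $\nu_1(\ga^k)=\sum_{\omega^k=1}\nu_\omega(\ga)$ hold.

(ii) The function $\omega\mapsto i_\omega(\ga)$ is invariant under complex conjugation, and locally constant away from the eigenvalues of $\ga(T)$. Its one-sided limits at $\omega$ differ by at most $m_\omega$. For $\omega=\pm1$, the number $i_\omega(\ga)+\nu_\omega(\ga)$ exceeds their common value by at most $m_\omega/2$.

(iii) For all $k\in\N$, we have $k\hat i(\ga)-n\le i_1(\ga^k)\le i_1(\ga^k)+\nu_1(\ga^k)\le k\hat i(\ga)+n$.}

\medskip

Part (ii) restates the relations $S^+-S^-=P-Q$ and $\nu_\omega-S^+\le Q$ between the splitting numbers $S^\pm$ and the Krein type $(P,Q)$ of $\omega$. At $\omega=\pm1$ one has $P=Q=m_\omega/2$.

\medskip

{\bf Proposition 6.2.} (cf. Sections I.4 and I.5 of \cite{Eke}, and Section 15.1 of \cite{Lon}) {\it Let $\ga$ be the fundamental solution of $\dot\xi=JM(t)\xi$, where $M$ is continuous, symmetric and $T$-periodic with $M\ge\lambda I>0$. Then}
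\[
i_1(\ga^k)=n+\sum_{0<t<kT}\dim\ker(\ga(t)-I).
\]
{\it In particular, $i_1(\ga^k)$ and $i_1(\ga^k)+\nu_1(\ga^k)$ are non-decreasing in $k$. Moreover $i_\omega(\ga)\ge0$ for all $\omega$, and $i_\omega(\ga)\ge n$ for $\omega=e^{i\theta}$ with $|\theta|<\lambda T$.}

\medskip

The last assertion follows by comparison with $M=\lambda I$. Indeed, for $\omega\ne1$ the number $i_\omega(\ga)$ is the Morse index of the dual quadratic form, which does not decrease when $M$ increases.

For a closed characteristic $(\tau,y)$ on $\Sg\in\Hc(2n)$, let $\ga_y:[0,\tau]\to{\rm Sp}(2n)$ be the fundamental solution of $\dot\xi=J\tilde H''(y(t))\xi$. Here $\tilde H=\frac43H^{3/4}$ is homogeneous of degree $\frac32$, and its gradient agrees with that of $H$ on $\Sg$.

\medskip

{\bf Proposition 6.3.} (cf. \cite{EkH}, Section V.3 of \cite{Eke}, and \cite{GGM}; for (iv), \cite{CrW}) {\it There are numbers $c_1(\Sg)\le c_2(\Sg)\le\cdots$ with the following properties.

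(i) For each $k\in\N$, some prime $(\tau,y)$ and some $m\in\N$ satisfy}
\[
c_k(\Sg)=m\tau,\qquad i_1(\ga_y^m)\le2k-2+n\le i_1(\ga_y^m)+\nu_1(\ga_y^m)-1 .
\]
{\it We say that this iterate carries $c_k(\Sg)$, and we call $2k-2+n$ the degree of $c_k(\Sg)$.

(ii) If $c_k(\Sg)=c_{k+1}(\Sg)$, then ${\cal N}(\Sg,c_k(\Sg))=\infty$.

(iii) If $\Sg$ lies in the ball $\{\pi|z|^2\le\rho\}$, then $c_k(\Sg)\le\rho\lceil k/n\rceil$.

(iv) If $\Sg$ encloses the ball $\{\pi|z|^2<1\}$, then every closed characteristic has action at least $1$.}

\end{document}
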